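# Twisted Guo–Jacquet central values: non-vanishing with density tending to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an imaginary quadratic field and $n\ge4$. We consider cuspidal representations $\Pi$ of $GL_{2n}$ over $\mathbb Q$ of symplectic type, of fixed sufficiently regular weight and of growing depth at a prime split in $E$. For every $\epsilon>0$ and all but finitely many anticyclotomic characters $\chi$ of larger weight and root number $+1$, unramified at that prime, we prove that $L(\frac12,\Pi_E\otimes\chi)\neq0$ on a set of upper harmonic density greater than $1-\epsilon$. Mollified moments show that few $\Pi$ vanish for many $\chi$ at once. The theta correspondence shows that the vanishing loci are cut out by submodules of a single Noetherian Iwasawa module. Together these facts force the individual loci to be small.

## 1. Introduction

Let $\Pi$ be a cuspidal representation of $GL_{2n}(\mathbb A)$ of symplectic type and $E/\mathbb Q$ a quadratic field. Waldspurger [Wal] for $n=1$, and the conjecture of Guo and Jacquet [Guo] in general, relate $L(\frac12,\Pi_E)$ to periods over $GL_{n,E}$. The trace formula designed for this problem was constructed infinitesimally by Li [Li] and globally by Chaudouard–Li [CL]. Matringe–Offen–Yang [MOY] have characterised the non-vanishing of the period. Xue–Zhang [XZ] extended the conjecture to $L(\frac12,\Pi_E\otimes\chi)$, where $\chi$ is a character of $\mathbb A_E^\times/E^\times\mathbb A^\times$, as in Waldspurger's theorem.

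These criteria do not say how often the central value is non-zero. One expects this for almost all $\Pi$ when the root number is $+1$. Mollification gives a fixed proportion, for instance one half in the work of Iwaniec–Sarnak [IS] on $GL_2$. Proportion one has recently been reached for some families on $GL_2$, see [OAI] and [PH]. On $GL_{2n}$, Dimitrov–Januszewski–Raghuram [DJR] treat cyclotomic twists of a fixed ordinary $\Pi$, which are not self-dual. We know of no published result giving a proportion close to one as $\Pi$ varies in a self-dual family of fixed higher rank.

To state our result, fix $n\geq4$, an imaginary quadratic field $E$, and a prime $p\nmid 2n$ split in $E$. Fix also an odd prime $\ell\neq p$ unramified in $E$, and inert if $n$ is odd. We regard $\Pi$ as the transfer of a generic cuspidal representation $\pi$ of split $SO_{2n+1}$. Let $\mathfrak F(\sigma_p)$ be the finite set of those $\pi$ which are unramified outside $\{\infty,\ell,p\}$ and have the following components:

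- a fixed generic discrete series $\sigma_\infty$, with parameter $\lambda_1>\dots>\lambda_n>0$;
- a fixed simple supercuspidal representation $\sigma_\ell$;
- a supercuspidal representation $\sigma_p$ of level $m$ (Section 3.1), whose conductor is $p^{2nm+1}$.

We assume throughout that $\lambda_n$ and the $\lambda_i-\lambda_{i+1}$ exceed a constant depending only on $n$. Each $\pi$ carries the harmonic weight $w_\pi$ of the Kuznetsov formula, and $\sum_\pi w_\pi\to1$ as $m\to\infty$.

Let $\mathcal X$ be the set of characters of $\mathbb A_E^\times/E^\times\mathbb A^\times$ which are unramified at $p$ and satisfy $\chi_\infty(z)=(z/\bar z)^l$ with $l>\lambda_1$. The root number of $\Pi_E\otimes\chi$ depends only on $\chi$. It is $+1$ on an infinite subset $\mathcal X^+$, which is all of $\mathcal X$ if $\ell$ splits.

**Theorem 1.1** (see Theorem 7.1). *Every sequence of $\sigma_p$ with $m\to\infty$ has a subsequence along which*
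$$\delta(\chi)=\lim\sum_{\pi\in\mathfrak F(\sigma_p),\ L(1/2,\Pi_E\otimes\chi)\neq0}w_\pi$$
*exists for all $\chi\in\mathcal X^+$, and such that for every $\epsilon>0$ we have $\delta(\chi)>1-\epsilon$ for all but finitely many $\chi\in\mathcal X^+$.*

The conductor of $\chi$ is arbitrary away from $p$. Thus $\chi$ may be kept fixed while the family is twisted by quadratic characters. One also obtains simultaneous non-vanishing of arbitrarily many twists with $n$ fixed (Corollary 7.2).

The proof has an analytic half and an algebraic half. Let $B_\chi$ be the set of $\pi$, in the union of all the $\mathfrak F(\sigma_p)$, for which $L(\frac12,\Pi_E\otimes\chi)=0$.

**Theorem 1.2** (see Theorem 5.1). *For finite $\mathcal Y\subset\mathcal X^+$, the set $\bigcap_{\chi\in\mathcal Y}B_\chi$ has upper harmonic density $O_n(1/|\mathcal Y|)$.*

**Theorem 1.3** (see Theorem 6.1). *The finite intersections of the sets $B_\chi$, $\chi\in\mathcal X$, satisfy the descending chain condition.*

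Several ingredients have precedents. The summation formula behind Theorem 1.2 has the shape predicted in [CFKRS]. It is a stable average in the spirit of [Ne], and [JN] is close in its use of periods for moments of higher rank. The $p$-adic boundedness of theta functions at CM points goes back to Katz and was exploited by Finis [Fi]. It is the counterpart of the Eisenstein measure of [EHLS]. Non-commutative Iwasawa algebras were used to count automorphic forms by Calegari–Emerton [CE].

Sections 2 and 3 set up the integrals and the family. Sections 4 and 5 prove Theorem 1.2, Section 6 proves Theorem 1.3, and Section 7 combines them.

We end with the limits of the result. It does not reach the untwisted value $L(\frac12,\Pi_E)$, since Theorem 1.3 needs $l>\lambda_1$. Densities are harmonic, and we do not prove that they exist without passing to a subsequence. Finally, Section 6 uses the endoscopic classification for unitary groups [Mok], [KMSW], for cuspidal parameters only.

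## 2. Notation

### 2.1. Groups

Let $G$ be split $SO_{2n+1}$ for an antidiagonal form in a basis $v_1,\dots,v_{2n+1}$, and put $V_i=\langle v_1,\dots,v_i\rangle$. Let $N$ be the upper unipotent subgroup and $GL_n$ the Siegel Levi subgroup. Fix a pinning, with root subgroups $U_\beta$. The standard character $\psi$ of $\mathbb A/\mathbb Q$ gives a generic character of $N$, also written $\psi$. The Whittaker coefficient of a form $\varphi$ is $W_\varphi$.

For $0\le k\le n$ put
$$R=\{g\in G:\ gv_i\in v_i+\langle v_{k+1},\dots,v_{i-1}\rangle\text{ for }k<i\le n+1\}.$$
Then $R=H\ltimes N'$, where $H=SO_{2k}$ acts on the first and last $k$ basis vectors and $N'$ is unipotent. Let $\psi_R$ be the character of $R$ which is $\psi$ on the last $n-k$ simple root groups and is trivial on $H$ and on the other root groups. Put $N_R=N\cap R$ and $N_H=N\cap H$. Let $P\subset H$ be the Siegel parabolic subgroup stabilising $V_k$, and $\bar U$ the opposite unipotent radical. Over any field,
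$$NR=\{g\in G:\ gv_i\in v_i+V_{i-1}\text{ for }k<i\le n+1\}.\tag{2.1}$$
Indeed, $N\cap GL_n$ can move $gv_{k+1},\dots,gv_n$ back to $v_{k+1},\dots,v_n$, and the Siegel radical of $G$ can then do the same for $gv_{n+1}$. In particular $NR$ is closed.

### 2.2. Hecke polynomials

For a prime $q$ and $c\in USp(2n)$, let $W_c$ be the spherical Whittaker function with Satake parameter $c$ and $W_c(1)=1$. Let $dc$ be the probability Haar measure.

A *Hecke polynomial* $T$ is a finite linear combination of products $\prod_q\operatorname{tr}V_{\nu_q}(c_q)$ of irreducible characters of $USp(2n)$. Its *height* is the largest $\prod_qq^{\nu_{q,1}}$ that occurs, where $\nu_{q,1}$ is the first coordinate of the highest weight. By the Casselman–Shalika formula,
$$f_T=\int T(c)\,\textstyle\bigotimes_qW_{c_q}\,dc$$
is bounded by $\|T\|_\infty$, and is supported on the sets $\prod_qN(\mathbb Q_q)\nu_q(q)G(\mathbb Z_q)$ for the $\nu$ occurring in $T$.

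### 2.3. Rankin–Selberg integrals

Let $f$ be a function on $G$ transforming by $\psi$ on the left under $N$. Let $F$ be a function on $H=R/N'$ transforming by $\psi^{-1}$ under $N_H$. Locally and globally, put
$$Z(f,F)=\int_{N_R\backslash R}f(r)F(r)\psi_R(r)^{-1}dr=\int_{N_H\backslash H}\int_{\bar X}f(\bar xh)F(h)\,d\bar x\,dh .$$
Here $\bar X\subset GL_n$ is the lower unipotent block of size $(n-k)\times k$. For automorphic functions $\varphi$ on $G$ and $\mathcal E$ on $H$ put
$$\mathcal P(\varphi,\mathcal E)=\int_{[R]}\varphi\,\mathcal E\,\psi_R^{-1},\qquad \mathcal E^\psi(h)=\int_{[N_H]}\mathcal E(uh)\psi(u)\,du .$$
We use the following facts from [Gi] and [So]. Induction from $P$ is normalised, and $\tau$ is a representation of $GL_k$. Sections are made scalar by a Whittaker functional of $\tau$.

**(Z1)** If $\varphi$ is a cusp form and $\mathcal E$ is the Eisenstein series of a section $F$, then $\mathcal P(\varphi,\mathcal E)=Z(W_\varphi,F)$ in the range of convergence. The unfolding uses only the cuspidality of $\varphi$, so $\tau$ may itself be Eisenstein.

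**(Z2)** For normalised unramified data, $Z(W_c,F^\circ)=L(\frac12,c\times\tau)/L(1,\tau,\wedge^2)$.

**(Z3)** At the real place, the local integral is not identically zero at any given value of the parameter [So, §7].

**(Z4)** For $k=1$, write $Z(s,W)$ for the integral with $F=|\cdot|^{s-1/2}$. Then $Z(1-s,\sigma(w_0)W)=\gamma(s,\sigma,\psi)Z(s,W)$, where $w_0$ exchanges $v_1$ and $v_{2n+1}$ and is $-1$ on the other $v_i$.

At a finite place, the integral for a fixed translate of $W_c$ converges absolutely, uniformly in $c$, when the exponents of $\tau$ have real part $>-\frac12$. Indeed, after moving $\bar x$ to the right of $GL_k$, the integrand has compact support in $\bar x$ [So, §4]. The tempered bound for $W_c$ then leaves an integral of $\prod|a_i|^\epsilon$ times powers of logarithms over $|a_1|\ll\dots\ll|a_k|\ll1$.

## 3. The family

### 3.1. The local component at $p$

Let $m\ge1$ and $t=m+\frac1{2n}$. Let $x$ be the point of the standard apartment of $G(\mathbb Q_p)$ at which every simple root has value $t$. Thus $U_\beta(p^j\mathbb Z_p)$ lies in the Moy–Prasad group $G_{x,s}$ exactly when $j+t\operatorname{ht}\beta\ge s$.

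The point $x$ is the barycentre of an alcove. Its stabiliser is $J=I\cup Iu$, where $I=G_{x,0}$ and
$$uv_1=p^av_{2n+1},\quad uv_{2n+1}=p^{-a}v_1,\quad uv_i=-v_i\text{ otherwise},\qquad a=2nm+1 .$$
We have $NJ=NI^-\cup NI^-u$, where $I^-$ is the lower triangular part of $I$. Elements of $I^-$ have units on the diagonal and entries in $p^m\mathbb Z_p$ below it.

The quotient $G_{x,t-1}/G_{x,(t-1)+}$ is the product of $n+1$ affine root groups, whose gradients are the simple roots and the lowest root. A character of it is *affine generic* if it is non-trivial on each factor. A generic irreducible supercuspidal $\sigma_p$ has *level $m$* if it contains such a character.

Such representations exist for every $m$. The compact induction of an affine generic character is a finite sum of supercuspidal representations, by the argument of [RY, §2], and one summand is generic by Mackey theory. Level one gives the simple supercuspidals.

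**Lemma 3.1.** *A Whittaker function transforming under $G_{x,t-1}$ by an affine generic character is supported in $NJ$.*

*Proof.* The group $I$ permutes the affine generic characters. By the Iwasawa decomposition, it is enough to show that $W(w)\ne0$ implies $wx=x$ for $w$ in the normaliser of the torus.

Let $\beta$ be one of the $n+1$ affine roots, and suppose that $w\beta$ has positive gradient. Then $\psi$ is non-trivial on $U_{w\beta}$ and trivial on $U_{w\beta+1}$. So $w\beta=\alpha-1$ with $\alpha$ simple, and $\alpha(wx)=t$.

The gradients of the $w\beta$ span the root space and satisfy a linear relation with positive coefficients. This relation shows that the negative gradients involve only the simple roots $\alpha$ just found. Hence every simple root occurs, and $wx=x$. ∎

### 3.2. Test vectors

We use a form of Howe vectors. For a prime $q$ and $e\ge1$, let $N(e)$ be generated by the $U_\beta(q^{-e\operatorname{ht}\beta}\mathbb Z_q)$ with $\beta>0$. Let $\bar B(e)$ be the group of lower triangular $b\in GL_n(\mathbb Q_q)$ with $b_{ij}-\delta_{ij}\in q^{e(i-j+1)}\mathbb Z_q$. Call a Whittaker function *$e$-adapted* if it is right $\bar B(e)$-invariant and transforms by $\psi$ under $N(e)$.

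**Lemma 3.2.** *Let $W$ be $e$-adapted.*

1. *The restriction of $W$ to $GL_n$ is supported in $(N\cap GL_n)\bar B(e)$.*
2. *Let $\bar U_0\subset\bar U$ be a compact open subgroup fixing $W$. Let $\xi$ be a Whittaker function of $\tau$ fixed by the principal congruence subgroup of level $q^e$. Let $F$ be the section supported on $P\bar U_0$ and equal to $\xi$ on $\bar U_0$. Then $Z(W,F)=c\,W(1)\xi(1)$, where $c>0$ is a volume depending only on $e$ and $\bar U_0$.*

*Proof.* Let $W(g)\ne0$ with $g\in GL_n$. Equivariance under the short root groups gives $\psi(\sum_ig_{ni}y_i)=\psi(y_n)$ for all $y_i\in q^{-e(n+1-i)}\mathbb Z_q$. So $g$ has the same last row as an element of $\bar B(e)$. Modulo $N$ and $\bar B(e)$ we may then take $g\in GL_{n-1}$. Repeating the argument with the columns $n,n-1,\dots,2$ proves (1).

In (2), the integral is a volume times an integral over $\bar X\cdot(N\cap GL_k)\backslash GL_k$. By (1), its integrand is $W(1)\xi(1)$ on the image of $\bar B(e)\cap\bar X\,GL_k$ and zero elsewhere. ∎

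Suppose $W$ is fixed by the principal congruence subgroup $K(q^e)$. Let $W^\flat$ be its average against $\psi^{-1}$ over $N(e)$. Then $W^\flat(1)=W(1)$, and $W^\flat$ is $e$-adapted. To see the invariance, conjugate $K(q^e)$ by $\rho^\vee(q^{-e})$. The resulting group contains $\bar B(e)$ and is normalised by $N(e)$. Its lower triangular part fixes $W$, and its upper unipotent part lies in $N(e)\cap\ker\psi$. By its Iwahori factorisation it fixes $W^\flat$.

At $p$, start with a Whittaker function of $\sigma_p$ as in Lemma 3.1. Translate it by $J$ and scale it so that its maximum modulus is attained at the identity, with value $1$. Then average against $\psi^{-1}$ over $N(m)=N\cap I$. The group $G_{x,(t-1)+}$ is normal in $J$ and contains $\bar B(m)$. We therefore obtain an $m$-adapted Whittaker function $f_p$ of $\sigma_p$, fixed by $G_{x,(t-1)+}$, with
$$\operatorname{supp}f_p\subset NJ,\qquad |f_p|\le f_p(1)=1 .$$

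**Lemma 3.3.** *The factor $\gamma(s,\sigma_p,\psi)$ is a monomial in $p^{-s}$ of degree $\pm a$.*

*Proof.* Take $k=1$. If $\bar x\operatorname{diag}(y,1,\dots,1,y^{-1})\in NJ$, comparing last rows excludes the coset $NI^-u$ and gives $|y|=1$. So $Z(s,W)$ is constant for every $W$ supported in $NJ$. This applies to $f_p$, where the constant is non-zero by Lemma 3.2, and to $\sigma_p(u)f_p$. Since $w_0$ differs from $u$ by $\operatorname{diag}(p^{\pm a},1,\dots,1,p^{\mp a})$, we conclude by (Z4). ∎

### 3.3. Global representations

Put $S=\{\infty,\ell,p\}$. We realise $\pi\in\mathfrak F(\sigma_p)$ in the orthogonal complement of the cusp forms with vanishing Whittaker coefficient. If $\varphi\in\pi$ has Whittaker function $W_S\otimes\bigotimes_{q\notin S}W_{c_q(\pi)}$, put
$$w_\pi=\|W_S\|^2_{L^2(N\backslash G)}\big/\|\varphi\|^2 .$$
By Schur's lemma this does not depend on $W_S$.

The transfer $\Pi$ of [CKPSS] preserves local $\gamma$-factors. Its component $\Pi_\ell$ is simple supercuspidal [Ad], [Oi]. So $\Pi$ and $\Pi_E$ are cuspidal, and they are tempered by [HT], [Ca]. Lemma 3.3 then shows that $\Pi_p$ has conductor $p^a$ and trivial $L$-factor. In particular, *no unramified character occurs in the cuspidal support of $\Pi_p$.*

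**Lemma 3.4.** *For $\chi\in\mathcal X$, the root number of $\Pi_E\otimes\chi$ is the product of its local factors above $\ell$. It is $+1$ if $\ell$ splits, or if $\chi$ is sufficiently ramified at $\ell$.*

*Proof.* The two places above a split prime carry dual representations, and contribute $\chi_{\mathfrak q}(-1)^{2n}=1$. A non-split prime $q\neq\ell$ contributes $\varepsilon(\frac12,\chi_q)^{2n}$. This is $1$ because $\chi_q^{-1}$ is the Galois conjugate of $\chi_q$, so that $\varepsilon(\frac12,\chi_q)^2=\chi_q(-1)=1$. The complex place contributes $i^{4nl}=1$. The last assertion follows from the stability of $\varepsilon$-factors. ∎

## 4. A summation formula

For $\chi\in\mathcal X$, let $\tau_\chi$ be its automorphic induction to $GL_2$. It is cuspidal and self-dual, and its central character is the quadratic character $\eta$ of $E$. Distinct $\chi\in\mathcal X$ give distinct $\tau_\chi$.

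Let $j\in\{0,1,2\}$ and $k=2j\le n$. Take $\tau_1,\dots,\tau_j$ of this form, not necessarily distinct. For $\alpha\in\mathbb C^j$ put $\tau_\alpha=\boxplus_i\,\tau_i|\det|^{\alpha_i}$. Let $\Sigma\supset S\cup\{2\}$ be a finite set of places outside which the $\tau_i$ are unramified, and put $\Sigma'=\Sigma\setminus S$.

For a Hecke polynomial $T$ in variables $c_q$, with $q$ in a finite set $Q$ disjoint from $\Sigma$, put
$$\mathbb E_\alpha(T)=L^\Sigma(1,\tau_\alpha,\wedge^2)\int T(c)\prod_{q\in Q}\frac{L_q(\frac12,c_q\times\tau_\alpha)}{L_q(1,\tau_\alpha,\wedge^2)}\,dc .$$
This is independent of $Q$, since each quotient has mean $1$ by the invariant theory of $Sp_{2n}$. For $\varepsilon\in\{\pm1\}^j$ and $c=(c_q)_{q\in\Sigma'}$, put
$$\gamma_\varepsilon(\alpha,c)=\prod_{i:\,\varepsilon_i=-1}\ \prod_{v\in S}\gamma(\tfrac12+\alpha_i,\sigma_v\times\tau_{i,v})\prod_{q\in\Sigma'}\gamma(\tfrac12+\alpha_i,c_q\times\tau_{i,q}),$$
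and $\Gamma_\varepsilon(\alpha)=\int\gamma_\varepsilon(\alpha,c)\,dc$. Finally let $D(\alpha)=b(\alpha)L^\Sigma(1,\tau_\alpha,\wedge^2)$. Here $b(\alpha)=L^\Sigma(1+\alpha_1-\alpha_2,\tau_1\times\tau_2)$ if $j=2$, and $b=1$ otherwise.

**Theorem 4.1.** *Let $m$ be large and let $T$ have height at most $p^{m/4}$. For $\alpha$ in a neighbourhood of $0$ independent of $m$, and away from the poles of $D$,*
$$\sum_{\pi\in\mathfrak F(\sigma_p)}w_\pi T(\pi)L^\Sigma(\tfrac12,\Pi\times\tau_\alpha)=\sum_{\varepsilon}\Gamma_\varepsilon(\alpha)\,\mathbb E_{\varepsilon\alpha}(T)+O\big(|D(\alpha)|\,\|T\|_\infty\,p^{-m}\big).$$
*The implied constant is independent of $\sigma_p$, $T$ and $\alpha$. For $j=0$ one may take $\Sigma=S$, and the main term is $\int T\,dc$.*

The case $j=0$ shows that $\sum w_\pi\to1$, and that the Satake parameters at any finite set of primes outside $S$ become equidistributed.

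The geometric side rests on the following proposition. Write $P_f(g)=\sum_{\gamma\in N(\mathbb Q)\backslash G(\mathbb Q)}f(\gamma g)$, and let $\|g\|_v$ be the largest absolute value of an entry of $g_v$.

**Proposition 4.2.** *Let $f$ be compactly supported modulo $N(\mathbb A)$. Suppose that each point of its support lies in $N(\mathbb A)\omega$ for some $\omega$ with*
$$\omega_p\in I^-\cup I^-u,\qquad\textstyle\prod_{v\ne p}\|\omega\|_v<p^m .$$
*Let $\mathcal E$ be an Eisenstein series on $H$ induced from a cuspidal representation of $GL_2^{\,j}\subset GL_k$. Then $\mathcal P(P_f,\mathcal E)=Z(f,\mathcal E^\psi)$.*

*Proof.* Suppose that $f(\gamma r)\neq0$ with $\gamma\in G(\mathbb Q)$ and $r\in R(\mathbb A)$. Write $\gamma r=y\omega$ with $y\in N(\mathbb A)$. We claim that
$$\gamma v_i\in t_iv_i+V_{i-1},\quad t_i\in\mathbb Q^\times,\qquad k<i\le n+1 .$$
By induction on $i$, we have $\gamma rv_i\equiv\gamma v_i$ modulo $V_{i-1}(\mathbb A)$. Suppose the last non-zero coordinate of $\gamma v_i$ has index greater than $i$. As $y$ is upper unipotent, this rational number equals the same coordinate of $\omega v_i$ at every place. At $p$ that coordinate lies in $p^m\mathbb Z_p$, which contradicts the product formula.

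Hence $\gamma v_i\in V_i$, and its $i$-th coordinate $t_i$ is that of $\omega_pv_i$. This is a unit if $i>1$. If $i=1$ it is non-zero because $\gamma v_1\neq0$. The claim follows.

We have $t_{n+1}=\pm1$, with sign $+$ if $k=0$. Let $d\in G(\mathbb Q)$ act by $t_i$ on $v_i$ and by $t_i^{-1}$ on $v_{2n+2-i}$ for $k<i\le n+1$. On the remaining vectors let $d$ be the identity if $t_{n+1}=1$, and the exchange of $v_k$ and $v_{2n+2-k}$ otherwise. Then $d$ normalises $R$ and $N_H$, and $\gamma\in N(\mathbb Q)dR(\mathbb Q)$ by (2.1).

The contribution of this double coset has an inner integral over $[d^{-1}N_Rd]$. The last $n-k$ simple root groups make it vanish unless $t_{k+1}=\dots=t_{n+1}$.

If all the $t_i$ are $-1$, the inner integral factors through the constant term of $\mathcal E$ along $d^{-1}Pd$. This constant term is zero. Indeed, a Weyl element carrying $GL_2^{\,j}$ into the Levi subgroup of $d^{-1}Pd$ would have to change an odd number of signs.

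Only $d=1$ remains, and it contributes $Z(f,\mathcal E^\psi)$. ∎

*Proof of Theorem 4.1.* Every exponent written $O(m)$ below has an implied constant depending only on $n$.

*Step 1: the data.* Put $\|g\|_N=\inf_{y\in N}\|yg\|$, locally and adelically. Given $\kappa$, if $\sigma_\infty$ is sufficiently regular then its Whittaker functions and their derivatives are $O(\|g\|_N^{-\kappa})$. This follows from the bound of [TV] for the exponents of discrete series, from [Wa, §15.2], and from the rapid decay of Whittaker functions when a simple root is large. We shall take $\kappa$ large in terms of $n$.

Choose $f$ and a section $F=\bigotimes F_v$ induced from $\tau_\alpha$ as follows.

- At $\infty$, take $K$-finite data for $\sigma_\infty$ with $Z(f_\infty,F_\infty)\neq0$ at $\alpha=0$, by (Z3).
- At $\ell$, take $f_\ell=W^\flat$ for a Whittaker function $W$ of $\sigma_\ell$ with $W(1)=1$. At $q\in\Sigma'$, take $f_q=\int W_c^\flat\,dc$. Here $e$ is large and fixed, and the sections are those of Lemma 3.2.
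- At $p$, take the function $f_p$ of Section 3.2. Take $F_p$ as in Lemma 3.2, with $\xi$ spherical and $\bar U_0=\bar U(p^{4nm}\mathbb Z_p)$.
- Outside $\Sigma$, take $f_T$ and the spherical section.

For $c=(c_q)_{q\in\Sigma'}$ write $W_{\Sigma,c}=f_S\otimes\bigotimes_{q\in\Sigma'}W_{c_q}^\flat$. By Lemma 3.2, $z(\alpha)=Z(W_{\Sigma,c},F_\Sigma)$ is independent of $c$, and $|z(\alpha)|\gg p^{-O(m)}$ near $\alpha=0$.

Let $\mathcal E$ be the Eisenstein series of $F$. Up to a scalar of size $p^{O(m)}$, the section $F_p$ is the translate of a fixed section by a central element of $GL_k(\mathbb Q_p)$ of norm $p^{O(m)}$. Hence $\mathcal E$ is holomorphic in a fixed neighbourhood of $\alpha=0$. There it satisfies $|\mathcal E(h)|\ll p^{O(m)}\|h\|^{O(1)}$.

The series $P_f$ converges absolutely. It is cuspidal because $\sigma_\ell$ is supercuspidal. Unfolding its inner products with cusp forms gives
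$$P_f=\sum_\pi w_\pi T(\pi)\varphi_\pi,\tag{4.1}$$
where $\varphi_\pi\in\pi$ has Whittaker function $W_{\Sigma,c(\pi)}\otimes\bigotimes_{q\notin\Sigma}W_{c_q(\pi)}$.

*Step 2: the geometric side.* We claim that
$$\mathcal P(P_f,\mathcal E)=Z(f,\mathcal E^\psi)+O\big(\|T\|_\infty\,p^{O(m)-\kappa m/4}\big).\tag{4.2}$$
Write $f=f'+f''$, cutting $f_\infty$ off smoothly at $\|g\|_N\asymp p^{m/4}$. For large $m$, Proposition 4.2 applies to the compactly supported part $f'$.

For any $A$ depending only on $n$, the function $f''$ and its archimedean derivatives are $\ll\|T\|_\infty\,p^{O(m)-\kappa m/4}\|g\|_N^{-A}$. Summing over $N(\mathbb Q)\backslash G(\mathbb Q)$ gives the same bound for $P_{f''}$ and its derivatives, with $\|g\|^A$ in place of $\|g\|_N^{-A}$.

The function $P_{f''}$ is cuspidal of level $p^{O(m)}$. By [MW, I.2.10], it decays on a Siegel set like any prescribed power of the height, at the cost of finitely many derivatives and a factor $p^{O(m)}$. This bounds $\mathcal P(P_{f''},\mathcal E)$.

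Since $NR$ is closed, $\|\cdot\|_N$ restricts to a height function on $N_R\backslash R$, a large negative power of which is integrable. This bounds $Z(f'',\mathcal E^\psi)$ and proves (4.2).

For $j=0$ we have $R=N$, and (4.1) and (4.2) prove the theorem. From now on $j\geq1$.

*Step 3: the terms of $\mathcal E^\psi$.* The character $\psi$ is trivial on the radical of $P$ and generic on $GL_k$. The constant term of $\mathcal E$ along $P$ therefore gives
$$\mathcal E^\psi=\sum_\varepsilon F_\varepsilon,\qquad F_\varepsilon=F_{\varepsilon,\Sigma}\otimes F^\circ_{\varepsilon\alpha}.$$
Here $F_\varepsilon$ is the Whittaker coefficient on $GL_k$ of an intertwined section, induced from $\tau_{\varepsilon\alpha}$. It is factorisable, and we absorb all scalars in its component at $S$. Its components at $\Sigma'$ are then independent of $\sigma_p$. For $\varepsilon=(1,\dots,1)$ we have $F_{\varepsilon,\Sigma}=b(\alpha)^{-1}F_\Sigma$.

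By the functional equation, $\mathcal E$ is the Eisenstein series of each of the intertwined sections. So (Z1), (Z2) and analytic continuation give, for every $\varepsilon$,
$$\mathcal P(\varphi_\pi,\mathcal E)=Z(W_{\Sigma,c(\pi)},F_{\varepsilon,\Sigma})\frac{L^\Sigma(\frac12,\Pi\times\tau_{\varepsilon\alpha})}{L^\Sigma(1,\tau_{\varepsilon\alpha},\wedge^2)}=\frac{z(\alpha)}{D(\alpha)}L^\Sigma(\tfrac12,\Pi\times\tau_\alpha).\tag{4.3}$$
The functional equations of the $L(s,\Pi\times\tau_i)$ turn this into
$$Z(W_{\Sigma,c},F_{\varepsilon,\Sigma})=\frac{z(\alpha)}{D(\alpha)}\,\gamma_\varepsilon(\alpha,c)\,L^\Sigma(1,\tau_{\varepsilon\alpha},\wedge^2)\tag{4.4}$$
for $c=c(\pi)$ with $\pi\in\mathfrak F(\sigma_p)$.

In fact (4.4) holds for all $c$. Fix a generic $\alpha$, and divide the $\Sigma'$-part of the left side by the $\Sigma'$-part of $\gamma_\varepsilon$. The quotient is a continuous function of $c$ which does not depend on $\sigma_p$. By (4.4) it is constant on the parameters of each family. These become dense as $m\to\infty$ by the case $j=0$, so the quotient is constant.

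Integrating (4.4) over $c$, and using (Z2) outside $\Sigma$, gives
$$Z(f,F_\varepsilon)=\frac{z(\alpha)}{D(\alpha)}\,\Gamma_\varepsilon(\alpha)\,\mathbb E_{\varepsilon\alpha}(T).$$
Insert this, (4.1) and (4.3) in (4.2), and multiply by $D(\alpha)/z(\alpha)$. Taking $\kappa$ large completes the proof. ∎

## 5. Mollified moments

**Theorem 5.1.** *There is a constant $A_n$ such that, for every non-empty finite $\mathcal Y\subset\mathcal X^+$,*
$$\limsup_{m\to\infty}\ \sum_{\pi\in\mathfrak F(\sigma_p)\cap\bigcap_{\chi\in\mathcal Y}B_\chi}w_\pi\le\frac{A_n}{|\mathcal Y|}.$$

*Proof.* Choose one set $\Sigma$ for all $\chi\in\mathcal Y$. Fix a smooth real function $h$ supported in $[-1,1]$ with $h(0)=1$, and put $Y=p^{m/20}$. Define
$$u_{q,\chi}=1-L_q(\tfrac12,c_q\times\tau_\chi)^{-1},\qquad M_\chi=\sum_{(d,\Sigma)=1}\mu(d)\,h\Big(\frac{\log d}{\log Y}\Big)\prod_{q\mid d}u_{q,\chi},$$
and
$$X_\chi(\pi)=\tfrac12L^\Sigma(\tfrac12,\Pi\times\tau_\chi)M_\chi(\pi).$$
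The function $X_\chi$ is real and vanishes on $B_\chi$. So the sum in the theorem is at most
$$\sum_\pi w_\pi\Big(1-\frac1{|\mathcal Y|}\sum_{\chi\in\mathcal Y}X_\chi(\pi)\Big)^2 .$$
On expanding the square, the theorem follows from the next proposition. ∎

**Proposition 5.2.** *As $m\to\infty$, for distinct $\chi,\chi'\in\mathcal Y$,*
$$\sum w_\pi X_\chi\to1,\qquad\sum w_\pi X_\chi X_{\chi'}\to1,\qquad\limsup\sum w_\pi X_\chi^2\le A_n,$$
*where $A_n$ is independent of $\chi$ and $\Sigma$.*

*Proof.* Apply Theorem 4.1 with $j=1$ or $2$, with $\tau_i=\tau_{\chi_i}$, and with $T=\prod_iM_{\chi_i}$. The height of $T$ is at most $Y^4$, and $\|T\|_\infty\ll Y^2$. We only use $\alpha$ with $|\alpha_i|\le1/(2\log Y)$ and $D(\alpha)\ll m^2$. The error term therefore tends to zero.

Following the device of [GT], write $e^xh(x)=\int g(t)e^{-itx}dt$. Then $g$ decays rapidly and $\int g=1$. With $z_i=(1+it_i)/\log Y$ we get
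$$\mathbb E_\alpha(T)=\int\mathcal Q(\alpha,z)\prod_ig(t_i)\,dt_i,\qquad\mathcal Q=L^\Sigma(1,\tau_\alpha,\wedge^2)\prod_{q\notin\Sigma}\frac{e_q}{L_q(1,\tau_\alpha,\wedge^2)},$$
where
$$e_q=\int\prod_iL_q(\tfrac12+\alpha_i,c\times\tau_i)\,(1-q^{-z_i}u_{q,\chi_i})\,dc .$$
The product converges absolutely because all the $z_i$ and $z_i+\alpha_{i'}$ have positive real part. Note that $e_q=1$ at $\alpha=z=0$.

Let $a_i=a_i(q)$ be the Hecke eigenvalue of $\tau_i$. The characters of the standard representation, of $\operatorname{Sym}^2$ and of $\wedge^2$ have means $0$, $0$ and $1$. So for $j=2$,
$$e_q=1+\frac1q\sum_i\Big(\eta(q)(q^{-2\alpha_i}-q^{-z_i})+a_i^2(q^{-z_i}-q^{-z_i-\alpha_i})\Big)+\frac{a_1a_2}q\prod_i(q^{-\alpha_i}-q^{-z_i})+O(q^{-4/3})$$
when the real parts of the variables are small. Put $L(s)=L^\Sigma(1+s,\eta)$ and $L_{ii'}(s)=L^\Sigma(1+s,\tau_i\times\tau_{i'})$. Then
$$\mathcal Q=C(\alpha,z)\prod_i\frac{L(2\alpha_i)L_{ii}(z_i)}{L(z_i)L_{ii}(z_i+\alpha_i)}\cdot\frac{L_{12}(\alpha_1+\alpha_2)L_{12}(z_1+z_2)}{L_{12}(\alpha_1+z_2)L_{12}(\alpha_2+z_1)},\tag{5.1}$$
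where $C$ is holomorphic and bounded, and $C(0,0)=1$. For $j=1$ the last fraction is absent.

We have $\mathcal Q\ll(\log Y)^{O(1)}$. So we may restrict the integral to $|t_i|\le(\log Y)^{1/2}$, where all the arguments in (5.1) tend to $0$.

Suppose first that $j=1$, or that $\tau_1\ne\tau_2$, and take $\alpha=0$. The functions $L$ and $L_{12}$ are holomorphic and non-zero at $0$, so $\mathbb E_0(T)\to1$. Each $\gamma_\varepsilon(0,c)$ is a product of global root numbers, and hence equals $1$. The sum over $\varepsilon$ tends to $2^j$, which gives the first two limits.

Suppose now that $\tau_1=\tau_2$. Take $|\alpha_1|=1/(2\log Y)$ and $|\alpha_2|=1/(4\log Y)$. All the $L_{ii'}$ are equal and have a simple pole at $0$. Its residue cancels in (5.1), so
$$\mathcal Q=(1+o(1))\frac{(z_1+\alpha_1)(z_2+\alpha_2)(\alpha_1+z_2)(\alpha_2+z_1)}{z_1z_2(\alpha_1+\alpha_2)(z_1+z_2)}\ll(1+|t_1|)(1+|t_2|),$$
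with an absolute constant. The same holds for each $\varepsilon\alpha$.

In $\gamma_\varepsilon$, the factors away from $p$ have modulus $1+o(1)$. Each factor at $p$ has modulus $p^{-2a\operatorname{Re}\alpha_i}\le e^{60n}$. Hence the left side of Theorem 4.1 is $O_n(1)+o(1)$ on this torus. It is entire in $\alpha$, so the same bound holds at $\alpha=0$. ∎

## 6. The chain condition

**Theorem 6.1.** *There are a Noetherian module $\mathcal M$ and submodules $\mathcal M_\chi$, for $\chi\in\mathcal X$, and $\mathcal A_\pi$, for $\pi\in\bigcup_{\sigma_p}\mathfrak F(\sigma_p)$, such that*
$$L(\tfrac12,\Pi_E\otimes\chi)=0\iff\mathcal M_\chi\subset\mathcal A_\pi .$$
*In particular, the finite intersections of the sets $B_\chi$ satisfy the descending chain condition.*

### 6.1. Measures

Let $\breve{\mathbb Q}_p$ be the completed maximal unramified extension of $\mathbb Q_p$. Identify $\mathbb C$, as an abstract field, with an algebraic closure of $\breve{\mathbb Q}_p$. A *measure* on a compact totally disconnected space is a linear form on the locally constant functions whose values on $\mathbb Z$-valued functions lie in a bounded subset of some finite extension $L/\breve{\mathbb Q}_p$. Measures are stable under complex linear combinations and products.

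The measures on $K=GL_{2n}(\mathbb Z_p)$ form the convolution algebra $\Lambda=\bigcup_L\mathcal O_L[[K]][1/p]$.

**Lemma 6.2.** *The ring $\Lambda$ is right Noetherian.*

*Proof.* The rings $\mathcal O_L[[K]]$ and $\overline{\mathbb F}_p[[K]]$ are Noetherian by Lazard's theorem [La]. A finitely generated right ideal $\mathfrak a$ is defined over some $L$. Put $\mathfrak a^\circ=\mathfrak a\cap\mathcal O_L[[K]]$. Its image $\bar{\mathfrak a}$ in $\overline{\mathbb F}_p[[K]]$ does not depend on $L$.

If $\mathfrak a\subset\mathfrak b$ and $\bar{\mathfrak a}=\bar{\mathfrak b}$, then $\mathfrak b^\circ=\mathfrak a^\circ+\varpi_L\mathfrak b^\circ$ over a common $L$. Nakayama's lemma gives $\mathfrak a=\mathfrak b$. So every ascending chain of finitely generated right ideals stabilises. ∎

### 6.2. Theta functions at CM points

Let $\mathbb W$ be a definite skew-Hermitian space over $E$, viewed as a symplectic space over $\mathbb Q$. Let $\theta$ be the theta functional on its Weil representation. For a prime $\mathfrak p\mid p$ of $E$, the polarisation $\mathbb W_p=\mathbb W_{\mathfrak p}\oplus\mathbb W_{\bar{\mathfrak p}}$ realises the component at $p$ on $\mathcal S(\mathbb W_{\mathfrak p})$. Archimedean vectors are taken to be polynomials in the Fock model.

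**Lemma 6.3.** *There is a choice of $\mathfrak p$, depending only on the sign of $\mathbb W$, with the following property. For every vector $\Phi^p$ away from $p$, the functional $\phi\mapsto\theta(\Phi^p\otimes\phi)$ is a measure on every compact open subset of $\mathbb W_{\mathfrak p}$.*

*Proof.* We use the following consequence of Katz's $q$-expansion principle and of his comparison of complex and $p$-adic values at CM points [Ka1], [Ka2]. Fix an elliptic curve with multiplication by an order of $E$, a level $M$ structure with $p\nmid M$, and an isomorphism of $\mu_{p^\infty}$ with the connected part of its $p$-divisible group. Fix an integral weight. Then there are $\Omega\in\mathbb C^\times$ and a finite extension $L/\breve{\mathbb Q}_p$ with this property: a nearly holomorphic form of that weight on any $\Gamma(M)\cap\Gamma_1(p^i)$, whose Fourier coefficients lie in $\mathbb Z[(4\pi y)^{-1}]$, takes at the given point a value in $\Omega\mathcal O_L$.

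The space $\mathbb W$ is an orthogonal sum of lines of the same sign. The functional $\theta$ is the product of theirs, and $\Phi^p$ is a finite sum of pure tensors. So we may assume that $\mathbb W$ is a line.

Use the Schrödinger model of a rational symplectic basis. There is $g_\infty\in SL_2(\mathbb R)$ carrying the Hermite functions to the Fock monomials, and $g_\infty\cdot i$ is a CM point. There is $g_p\in SL_2(\mathbb Q_p)$ carrying the rational polarisation to the two eigenlines of $E$, in either order. We choose the order for which the line fixed by the upper unipotent group corresponds to the connected part of the $p$-divisible group. This depends only on the CM type, hence only on the sign of $\mathbb W$. Changing $g_p$ by a diagonal element, we may assume that $\phi$ is supported in $\mathbb Z_p$.

By linearity, take $\Phi^p$ to be a Hermite function times a $\mathbb Z$-valued function, and let $\phi$ be $\mathbb Z$-valued. Then $\theta(\Phi^p\otimes\phi)$ is the value at $g_\infty g_p$ of a unary theta series $\theta_\phi$. This series is nearly holomorphic, with weight and prime-to-$p$ level independent of $\phi$. It is invariant under the upper unipotent subgroup of $SL_2(\mathbb Z_p)$. Up to a constant independent of $\phi$, its Fourier coefficients lie in $\mathbb Z[(4\pi y)^{-1}]$.

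If the functional is not zero, fix $\phi_0$ with $\theta_{\phi_0}(g_\infty g_p)\neq0$. Katz's theorem applied to the forms $\theta_\phi\theta_{\phi_0}$, which have integral weight, proves the lemma. ∎

### 6.3. Descent to a definite unitary group

Let $V$ be the positive definite Hermitian space of dimension $2n$ over $E$ which is split at every finite place, except at $\ell$ when $n$ is odd.

The representation $\Pi_E$ is cuspidal and conjugate symplectic. Its parameter is discrete at $\infty$ and at $\ell$, hence relevant for $U(V)$ at every place. By [Mok] and [KMSW, Theorem 1.7.1], every member of the corresponding global packet of $U(V)$ is automorphic.

We choose a member $\pi'$ with fixed components at $\infty$ and $\ell$, and unramified at the primes not dividing $p\ell\operatorname{disc}E$. At primes ramified in $E$, the packet consists of constituents of an unramified principal series, which have Iwahori-fixed vectors. So all the $\pi'$ have fixed vectors under one compact open subgroup $K^p$ away from $p$.

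Let $\tilde\chi$ be the character of $U(1)$ with $\tilde\chi(z/\bar z)=\chi(z)$. We use Weil representations with trivial splitting characters. The standard $L$-function of $\pi'\otimes\tilde\chi\circ\det$ is $L(s,\Pi_E\otimes\chi)$. It is entire, so the theta lifts to spaces of dimension less than $2n$ vanish. The Rallis inner product formula in equal rank ([Ya, §§9–10], see also [GQT, §1.7]) then gives:

> $L(\frac12,\Pi_E\otimes\chi)\neq0$ if and only if $\pi'\otimes\tilde\chi\circ\det$ has a non-zero theta lift to $U(W)$ for some skew-Hermitian space $W$ of dimension $2n$.

At the real place, the signature of such a $W$ is given by the numbers of positive and negative entries of the infinitesimal character [KV]. These entries are the $l\pm\lambda_i$, and they are all positive. Hence only definite $W$ of one fixed sign can occur, and one prime $\mathfrak p$ in Lemma 6.3 serves for all the spaces $V\otimes W$.

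We identify $U(V)(\mathbb Q_p)$ with $GL(V_{\mathfrak p})=GL_{2n}(\mathbb Q_p)$, and $V_{\mathfrak p}\otimes W_{\mathfrak p}$ with $M_{2n}(\mathbb Q_p)$. The group acts on $\mathcal S(M_{2n}(\mathbb Q_p))$ by left translation, twisted by an unramified character.

### 6.4. Proof of Theorem 6.1

By weak approximation,
$$U(V)(\mathbb A)=\coprod_iU(V)(\mathbb Q)\,g_i\,U(V)(\mathbb R)K^pK$$
with finitely many $g_i$, all trivial at $p$. Let $(b_j)$ be a basis of the matrix coefficients of the fixed representation $\pi'_\infty$. For $\varphi\in(\pi')^{K^p}$, write
$$\varphi(g_iyk)=\sum_jb_j(y)\varphi_{ij}(k),\qquad y\in U(V)(\mathbb R),\ k\in K .$$
The $\varphi_{ij}$ are locally constant functions on $K$.

Let $\mathcal M$ be the free right $\Lambda$-module on the pairs $(i,j)$. It is Noetherian by Lemma 6.2. Put
$$\mathcal A_\pi=\Big\{\mu\in\mathcal M:\ \sum_{i,j}\int_K\varphi_{ij}\,d\mu_{ij}=0\text{ for all }\varphi\in(\pi')^{K^p}\Big\}.$$
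This is a submodule, because $(\pi')^{K^p}$ is a smooth representation of $K$.

Fix $\chi$ and $W$. The theta lift vanishes if and only if
$$\Theta(\Phi^p,\phi,\varphi)=\int_{[U(V)]}\theta\big(\omega(g)(\Phi^p\otimes\phi)\big)\,\varphi(g)\,\tilde\chi(\det g)\,dg$$
vanishes for all $\Phi^p$, $\phi$ and $\varphi\in(\pi')^{K^p}$. Indeed these $\varphi$ generate $\pi'$, and all translations can be absorbed in the Schwartz function.

It is enough to take $\phi$ supported in $K$. Suppose that $\Theta$ vanishes for such $\phi$. By equivariance it vanishes on $\mathcal S(GL_{2n}(\mathbb Q_p))$. If it were not zero, an unramified twist of the contragredient of $\pi'_p$ would be a quotient of the space of Schwartz functions on the matrices of some rank $r<2n$. That space is induced from a representation of $GL_r\times GL_{2n-r}$ on which the second factor acts by an unramified character. This contradicts the fact that the cuspidal support of $\Pi_p$ contains no unramified character.

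Now $\tilde\chi\circ\det$ is trivial on $K$. Integrating first over $U(V)(\mathbb R)K^p$ gives
$$\Theta(\Phi^p,\phi,\varphi)=\sum_{i,j}\int_K\theta\big(\Phi^p_{ij}\otimes\phi(k^{-1}\,\cdot)\big)\,\varphi_{ij}(k)\,dk .$$
The vectors $\Phi^p_{ij}$ depend only on $\chi$, $W$ and $\Phi^p$, and not on $\pi$. By Lemma 6.3, $\theta(\Phi^p_{ij}\otimes\cdot)$ restricts to a measure $\mu_{ij}$ on $K$. For $\phi$ supported in $K$ we obtain
$$\Theta(\Phi^p,\phi,\varphi)=\int_K\phi(y)\sum_{i,j}\int_K\varphi_{ij}(xy^{-1})\,d\mu_{ij}(x)\,dy .$$
This vanishes for all $\phi$ and $\varphi$ exactly when $(\mu_{ij})\in\mathcal A_\pi$.

Let $\mathcal M_\chi$ be generated by the elements $(\mu_{ij})$, as $\Phi^p$ and the definite space $W$ of the fixed sign vary. The criterion of Section 6.3 gives the stated equivalence. A finite intersection of sets $B_\chi$ is cut out by the sum of the corresponding $\mathcal M_\chi$, so the chain condition follows. ∎

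## 7. Density of non-vanishing

**Theorem 7.1.** *Every sequence of $\sigma_p$ with $m\to\infty$ has a subsequence along which $\delta(\chi)$ exists for all $\chi\in\mathcal X^+$, and $\delta(\chi)\to1$ as $\chi$ leaves every finite subset of $\mathcal X^+$.*

**Corollary 7.2.** *Along this subsequence the following hold.*

1. *Fix $\chi\in\mathcal X^+$. As $d$ runs through the fundamental discriminants prime to $p\ell$, the harmonic density of the $\pi$ with $L(\frac12,(\Pi\otimes\chi_d)_E\otimes\chi)\neq0$ tends to $1$.*
2. *Given $r\geq1$ and $\epsilon>0$, for any $\chi_1,\dots,\chi_r$ outside a finite subset of $\mathcal X^+$, the product $\prod_iL(\frac12,\Pi_E\otimes\chi_i)$ is non-zero with harmonic density greater than $1-\epsilon$.*

*Proof of Corollary 7.2.* The characters $\chi\cdot(\chi_d\circ N_{E/\mathbb Q})$ lie in $\mathcal X^+$ by Lemma 3.4, and each arises from finitely many $d$. This gives (1). For (2), apply the theorem with $\epsilon/r$. ∎

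*Proof of Theorem 7.1.* The Boolean algebra generated by the $B_\chi$, $\chi\in\mathcal X^+$, is countable. Choose a subsequence along which
$$\mathfrak m(Z)=\lim\sum_{\pi\in\mathfrak F(\sigma_p)\cap Z}w_\pi$$
exists for every $Z$ in it. Then $\mathfrak m$ is a finitely additive probability measure, and $\delta(\chi)=1-\mathfrak m(B_\chi)$.

Let $\mathcal C$ consist of the whole set and the finite intersections of the $B_\chi$. We show that for every $Z\in\mathcal C$,
$$\mathfrak m(Z\cap B_\chi)\to0\quad\text{as }\chi\to\infty\text{ in }\mathcal X^+ .\tag{7.1}$$
The case of the whole set is the theorem.

If (7.1) fails, Theorem 6.1 provides a minimal $Z\in\mathcal C$ for which it fails. There are then $\epsilon>0$ and infinitely many $\chi$ with $\mathfrak m(Z\cap B_\chi)\ge\epsilon$. In particular $\mathfrak m(Z)\geq\epsilon$. By Theorem 5.1, $Z$ is contained in $B_\chi$ for at most $A_n/\epsilon$ characters $\chi$.

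So there are infinitely many $\chi$ for which $Z_\chi=Z\cap B_\chi$ is a proper subset of $Z$ of measure at least $\epsilon$. By minimality, (7.1) holds for each such $Z_\chi$. Given $r$, we can therefore choose $\chi_1,\dots,\chi_r$ among them, one after another, with $\mathfrak m(Z_{\chi_i}\cap Z_{\chi_{i'}})\le r^{-2}$ for $i<i'$. Then
$$1\ge\mathfrak m\Big(\bigcup_iZ_{\chi_i}\Big)\ge r\epsilon-\frac12,$$
which is false for large $r$. ∎

**Remark 7.3.** The inequality $l>\lambda_1$ is what makes the space $W$ of Section 6.3 definite. For $\chi=1$, the original case of Guo and Jacquet, $W$ has signature $(n,n)$. Its positive and negative parts then require opposite primes in Lemma 6.3, and our argument gives no chain condition.
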